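\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Det}{\operatorname{Det}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\tr}{\operatorname{tr}}

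\begin{document}

\title{Square classes of Reidemeister torsion for self-dual flat bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a flat bundle, with coefficients in a field of characteristic not two, over a closed oriented manifold $M$ of odd dimension $m$. If $E$ is symplectic and $m\equiv3\pmod4$, or special orthogonal of even rank and $m\equiv1\pmod4$, then its Reidemeister torsion has a well defined square class. Abdurrahman and Venkatesh identified this class with an \'etale Chern number for $m=3$. We compute it for every odd $m$. In the symplectic case it is the \'etale Chern class of $E$ paired with $w_{m-3}(M)$. In the orthogonal case it is given by the discriminant, the spinor norm paired with $w_{m-1}(M)$, and the sign $(-1)^{w_2(E)w_{m-2}(M)}$, which first appears in dimension five. In particular the square class is a homotopy invariant. The proofs use a version, over an arbitrary field, of the refined torsion of a $\Z_2$-graded complex with a chirality operator.
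\end{abstract}
\maketitle

\section{Introduction}

Let $\kk$ be a field of characteristic not two and let $E$ be a flat bundle of $\kk$-vector spaces over a closed oriented smooth manifold $M$ of odd dimension $m$. Suppose that $E$ is symplectic if $m\equiv3\pmod4$, and special orthogonal of even rank if $m\equiv1\pmod4$. Poincar\'e duality then turns the Reidemeister torsion into a square class $\tau(M,E)\in\kk^\times/2$, whether or not $E$ is acyclic. Abdurrahman and Venkatesh \cite{AV} studied this class as the topological counterpart of the central value of a symplectic $L$-function. They proved that for $m=3$ it is the integral of a class $c(E)\in H^3(M;\kk^\times/2)$ derived from the second \'etale Chern class. They define the invariant for all odd $m$ but compute it only for $m=3$, and they suggest that cohomological formulas of this kind are special to low dimensions \cite[Subsection 1.3]{AV}.

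For $m=1$ the computation is Zassenhaus' formula for the spinor norm \cite{Za}. For $m\ge5$ the closest results we know concern particular coefficients. Lusztig, Milnor and Peterson \cite{LMP} identified the de Rham invariant, which governs the power of $2$ in the untwisted torsion, with a Stiefel-Whitney number. Randal-Williams \cite{RW} studied its twisted version for local systems of unimodular lattices. Atiyah \cite{At} computed the Kervaire semicharacteristic of a double cover, and Farber \cite{Fa} related the phase of the torsion of a unitary bundle to the $\eta$-invariant.

In this paper we determine $\tau(M,E)$ in all odd dimensions and over all such fields. For $m\equiv3\pmod4$ we prove (Theorem \ref{T:sp}) that
\[
\tau(M,E)=\big\langle c(E)\cup w_{m-3}(M),[M]\big\rangle .
\]
For $m\equiv1\pmod4$ we prove (Theorem \ref{T:so}) that
\[
\tau(M,E)=\delta(E)^{\kappa(M)}\cdot(-1)^{\langle w_2(E)\cup w_{m-2}(M),[M]\rangle}\cdot\big\langle \theta(E)\cup w_{m-1}(M),[M]\big\rangle ,
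\]
where $\delta$ is the discriminant, $\kappa$ is the Kervaire semicharacteristic and $\theta$ is the spinor norm. The middle factor is invisible on the circle. It shows that the torsion of a flat $\SO(2r,\R)$-bundle can be negative, and says exactly when. The argument also gives a short new proof of the three dimensional theorem of \cite{AV}.

Our starting point is the refined torsion of Braverman and Kappeler \cite{BK}, in the $\Z_2$-graded form given to it by Huang \cite{Hu}. There a chirality operator singles out an element of the determinant line, which is then computed as the graded determinant of a signature operator. Over an arbitrary field, Poincar\'e duality determines this element up to a square. For the bundles considered here the signature operator is skew, so its graded determinant is a square. Hence $\tau(M,E)$ is a pure anomaly: it measures the difference between the cellular element and the chirality element. This gives the behaviour of $\tau$ under bordism, with exact signs, and produces the middle factor above. The use of bordism and of finite fields follows \cite{AV}. The reduction to quaternion and dihedral groups is a familiar device in surgery theory, cf. \cite{HMTW}.

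Section \ref{S:alg} contains the finite dimensional algebra. In Section \ref{S:def} we define $\tau(M,E)$. In Section \ref{S:bord} we compute its bordism anomaly and explain the passage to finite fields. The symplectic formula is proved in Section \ref{S:sp}, and the orthogonal formula in Section \ref{S:so}, which ends with some consequences of both.

The group $\kk^\times/2=\kk^\times/(\kk^\times)^2$ is written multiplicatively. The indices $\bar0$ and $\bar1$ denote the even and odd parts of a graded space.

\section{The square class of a finite dimensional complex with a duality}\label{S:alg}

This section adapts the construction of \cite[Section 2]{Hu} to complexes whose chirality operator is known only through a bilinear pairing. We work with spaces of even dimension, which removes the signs from the fusion isomorphisms.

\subsection{Even complexes}
An \emph{even complex} is a bounded cochain complex $(C,d)$ of finite dimensional $\kk$-vector spaces in which each $C^p$ has even dimension and carries a \emph{volume element}, that is, a nonzero element of $\Det(C^p)$. The wedge product of volume elements does not depend on their order. Hence $C^{\bar0}$ and $C^{\bar1}$ carry volume elements, and direct sums, shifts, duals and mapping cones of even complexes are even complexes.

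Let $H$ be the cohomology of $C$. A \emph{duality} on $C$ is a perfect pairing $[\cdot,\cdot]:H^{\bar0}\times H^{\bar1}\to\kk$.

\subsection{The square class}
Let $C$ be an even complex with a duality. Choose a chirality operator $\Gamma$ on $H$, that is, an involution exchanging $H^{\bar0}$ and $H^{\bar1}$. Choose graded decompositions $C=B\oplus H\oplus A$ with $B=dC$ and $B\oplus H=\Ker d$. Define an isomorphism $T:C^{\bar0}\to C^{\bar1}$ by
\begin{equation}\label{E:T}
T|_{B^{\bar0}}=(d|_{A^{\bar1}})^{-1},\qquad T|_{H^{\bar0}}=\Gamma,\qquad T|_{A^{\bar0}}=d .
\end{equation}
Another decomposition conjugates $T$ by a unipotent automorphism of $C$. So $\det T$, computed with the volume elements, depends only on $\Gamma$.

\begin{definition}
The \emph{square class} of $C$ is
\[
\tau(C):=\det T\cdot\det\big([x_i,\Gamma x_j]\big)\in\kk^\times/2,
\]
where $(x_i)$ is a basis of $H^{\bar0}$. For a quasi-isomorphism $f$ of even complexes we set $t(f):=\tau(\Cone f)$.
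\end{definition}

A change of $\Gamma$ multiplies the two factors by the same number, and a change of basis multiplies the second by a square. So $\tau(C)$ is well defined. If $C$ is acyclic, then all $A^p$ and $B^p$ have even dimension, and $\det T$ is the usual torsion of $C$, with no ambiguity of sign.

\begin{lemma}\label{L:alg}
\begin{enumerate}
\item[(a)] $\tau$ is multiplicative for direct sums. It is also multiplicative for short exact sequences, compatible with volume elements and dualities, in which the subcomplex or the quotient is acyclic.
\item[(b)] $t(f)$ depends only on the map induced on cohomology, and is multiplicative under composition. If $f$ is filtered and its graded pieces are quasi-isomorphisms of even complexes, then $t(f)$ is the product of their classes.
\item[(c)] If a quasi-isomorphism $f:C\to C'$ preserves dualities, then $\tau(C')=t(f)\tau(C)$.
\item[(d)] Let $U$ be a plane with a volume element. If $f_0$ is a quasi-isomorphism of based complexes, then $t(f_0\otimes1_U)=1$. If $C_0$ is a based complex with a duality and $U$ has a bilinear form of Gram determinant $1$, then $\tau(C_0\otimes U)=1$.
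\end{enumerate}
\end{lemma}
\begin{proof}
For a direct sum take $T$ and $\Gamma$ block diagonal. An exact sequence as in (a) splits, because an acyclic complex of vector spaces is contractible. Part (b) lists standard properties of the torsion of acyclic complexes, cf. \cite{Mi}; over a field, maps which agree on cohomology are homotopic. For (c), the mapping cylinder of $f$ contains $C$ with quotient $\Cone f$, and $C'$ with quotient $\Cone 1_C$. Apply (a), noting that $\tau(\Cone1_C)=1$ since the $C^p$ have even dimension. For (d), take $T$ and $\Gamma$ of the form $T_0\otimes1$ and $\Gamma_0\otimes1$. Both determinants are then squares.
\end{proof}

\subsection{Calculation of the square class when the duality is strict}

\begin{proposition}\label{P:strict}
Suppose that the duality is induced by a nondegenerate symmetric form $[\cdot,\cdot]$ on $C$, which pairs $C^{\bar0}$ with $C^{\bar1}$ and satisfies $[dx,y]=-[x,dy]$. Then $\tau(C)$ is the class of the Gram determinant of $C^{\bar0}\times C^{\bar1}\to\kk$ in bases of volume one.
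\end{proposition}
\begin{proof}
Let $g$ be this Gram determinant. The bilinear form $[x,Ty]$ on $C^{\bar0}$ has determinant $g\det T$ modulo squares. Since $B$ is orthogonal to $B\oplus H$, its matrix is block triangular for the decomposition $B^{\bar0}\oplus H^{\bar0}\oplus A^{\bar0}$. The diagonal blocks are the form $[dx',y']$ on $A^{\bar1}\cong B^{\bar0}$, the form $[x,\Gamma y]$ on $H^{\bar0}$, and the form $[x,dy]$ on $A^{\bar0}$. The first and the last are skew, so their determinants are squares of Pfaffians. Hence $g\det T=\det([x_i,\Gamma x_j])$ modulo squares.
\end{proof}

The two skew blocks are the two halves of the signature operator $\Gamma d$ of \cite{BK,Hu}, written as bilinear forms.

\section{The square class of a self-dual flat bundle}\label{S:def}

We now apply Section \ref{S:alg} to cellular cochains, and record the properties which follow directly from the definition.

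\subsection{The definition}
Fix an odd integer $m$. A flat bundle is \emph{orthogonal} if it has a flat nondegenerate symmetric form. A flat bundle $E$ is \emph{admissible} if either $m\equiv3\pmod4$ and $E$ has a flat symplectic form, or $m\equiv1\pmod4$ and $E$ is orthogonal of even rank with monodromy of determinant $1$. Let $\delta(E)\in\kk^\times/2$ be the Gram determinant of a fibre, taken to be the same on all components. It is trivial in the symplectic case.

Let $M$ be closed and oriented of dimension $m$. A CW structure on $M$ and a flat volume element on $E$ make $C(M,E)$ an even complex. Using the form on $E$ in the cup product, put
\begin{equation}\label{E:pair}
[a,b]:=s(p)\,\langle a\cup b,[M]\rangle,\qquad s(p):=(-1)^{p(p-1)/2},\quad a\in H^p(M,E).
\end{equation}
If the form on $E$ is $\epsilon$-symmetric, then $[b,a]=\epsilon s(m)[a,b]$, because $s(p+p')=(-1)^{pp'}s(p)s(p')$. For admissible $E$ we have $\epsilon s(m)=1$, so the pairing is symmetric.

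\begin{definition}
For admissible $E$ we set $\tau(M,E):=\tau\big(C(M,E)\big)$, with the duality \eqref{E:pair}.
\end{definition}

This does not depend on the volume element, since $\chi(M)=0$. It does not depend on the CW structure, by Lemma \ref{L:alg}(c): a homeomorphism is a simple homotopy equivalence \cite{Ch}, and the elements of $\pm\pi_1(M)$ act on $E$ with determinant $1$. For acyclic $E$ it is the class of the usual Reidemeister torsion. In general it is the invariant of \cite{AV} up to a normalization of the sign.

We write $\kappa(M,E)$ for $\dim H^{\bar0}(M,E)$ modulo $2$, and $\kappa(M)$ when $E=\kk$ is trivial. For $x\in H^1(M;\F_2)$, let $L_x$ be the flat line bundle with monodromy $(-1)^x$ and form $\langle1\rangle$.

\subsection{Elementary properties}

\begin{lemma}\label{L:elem}
\begin{enumerate}
\item[(a)] $\tau$ is multiplicative for disjoint unions and for orthogonal sums of admissible bundles.
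\item[(b)] If $\pi:M'\to M$ is a finite cover and $E'$ is admissible, then $\tau(M,\pi_*E')=\tau(M',E')$.
\item[(c)] If $U$ is the symplectic plane or the plane $\langle1,1\rangle$, according to $m$, then $\tau(M,L_x\otimes U)=1$.
\item[(d)] If $E$ is acyclic and $N$ is closed and oriented of dimension divisible by $4$, then $\tau(M\times N,E)=\tau(M,E)^{\chi(N)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (b) the two complexes coincide, together with their volume elements and dualities. The other parts follow from Lemma \ref{L:alg}; for (d), filter by the cells of $N$.
\end{proof}

\section{Bordism anomaly and the reduction to finite fields}\label{S:bord}

In this section we show that $\tau$ becomes a bordism invariant after a correction by the discriminant. We then collect the two tools which reduce the main theorems to explicit examples.

\subsection{The square class of a boundary}

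\begin{proposition}\label{P:bord}
Let $W$ be a compact oriented manifold with boundary $M$, where $\dim M=m$. If $E$ is an admissible bundle on $W$, then
\[
\tau(M,E)=\delta(E)^{\chi(W)}.
\]
If $m\equiv1\pmod4$ and $E$ is any orthogonal bundle on $W$, then $\kappa(M,E)\equiv\chi(W)\rank E\pmod 2$.
\end{proposition}
\begin{proof}
Triangulate $W$ and order the vertices. Put $C=C(W,E)$, and let $i:J\to C$ be the inclusion of the cochains vanishing on $M$. For $a\in C^p$ and $b\in C^{p'}$ with $p+p'=m+1$, set
\[
[a,b]_W=\tfrac12s(p)\big\langle a\cup b+\epsilon(-1)^{pp'}b\cup a,[W]\big\rangle .
\]
This form is skew, since $\epsilon s(m+1)=-1$. Define $[\cdot,\cdot]_M$ on cochains by the same formula; it induces \eqref{E:pair}. Stokes' formula reads
\begin{equation}\label{E:stokes}
[da,b]_W+[a,db]_W=(-1)^p[a,b]_M,\qquad a\in C^p,\ b\in C^{m-p}.
\end{equation}

Define a complex $S$ by
\[
S^p=J^{p+1}\oplus(J^{m+1-p})^*,\qquad d(u,\xi)=\big(-du,\ [u,\cdot]_W-\xi\circ d\big).
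\]
For $x=(u,\xi)\in S^p$ and $y=(v,\eta)\in S^{m-p}$ put $\{x,y\}=(-1)^p\big(\eta(u)-\xi(v)\big)$. This form is symmetric and nondegenerate. For $x\in S^p$ and $y\in S^{m-1-p}$ one finds
\[
\{dx,y\}=(-1)^p\big([u,v]_W-\xi(dv)+\eta(du)\big),
\]
which is skew in $x$ and $y$. The Gram matrix of $\{\cdot,\cdot\}$ is a permutation of blocks $\pm1$ of even size. Hence $\tau(S)=1$ by Proposition \ref{P:strict}.

The complex $\Cone i=J[1]\oplus C$, with $d(u,a)=(-du,u+da)$, has two quasi-isomorphisms
\[
C(M,E)\xleftarrow{\ f\ }\Cone i\xrightarrow{\ g\ }S,\qquad f(u,a)=a|_M,\quad g(u,a)=\big(u,[a,\cdot]_W\big).
\]
The kernel of $f$ is $\Cone1_J$, so $t(f)=1$. The map $g$ is the identity on the quotient $J[1]$ and Poincar\'e-Lefschetz duality on $C$. This duality is a simple equivalence \cite[Theorem 2.1]{Wa2}, and the identification $E\cong E^*$ contributes $\delta(E)$ for each cell. So $t(g)=\delta(E)^{\chi(W)}$. The cocycles of $\Cone i$ have the form $(-da,a)$, and by \eqref{E:stokes}
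\[
\{g(-da,a),g(-db,b)\}=(-1)^p\big([a,db]_W+[da,b]_W\big)=[a,b]_M .
\]
The first statement now follows from Lemma \ref{L:alg}(c).

The complex $S$ is also defined for an arbitrary orthogonal $E$. Its differentials $S^{\bar0}\to S^{\bar1}$ and $S^{\bar1}\to S^{\bar0}$ are skew forms, so they have even rank. Hence $\kappa(M,E)\equiv\dim S^{\bar0}=\dim J\equiv\chi(W)\rank E$.
\end{proof}

Let $G$ be a symplectic group, or a special orthogonal group of even degree, over $\kk$, regarded as a discrete group. By Proposition \ref{P:bord}, $\tau(M,E)\,\delta(E)^{\kappa(M)}$ is a homomorphism from the oriented bordism group $\Omega_m(BG)$ to $\kk^\times/2$.

\begin{remark}
The link between $m$ and the symmetry of $E$ cannot be dropped. On the circle, the symplectic bundle with monodromy $\operatorname{diag}(z,z^{-1})$, $z\ne1$, has torsion $-z$ modulo squares. Yet it bounds as soon as $\SL_2(\kk)$ is perfect.
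\end{remark}

\subsection{Generators of bordism groups}\label{SS:gen}
We use the following results of Wall \cite{Wa1} and Conner and Floyd \cite[Chapter II]{CF}, in which all groups are localized at $2$. The group $\Omega_j$ is a direct sum of copies of $\Z/2$ and, only when $4\mid j$, of $\Z_{(2)}$. The skeletal filtration of $\Omega_m(X)$ has quotients $H_p(X;\Omega_{m-p})$, naturally in $X$. For a closed oriented $p$-manifold $Y\to X$, the product $Y\times N$ represents $[Y]\otimes[N]$ in this quotient.

Thus a homomorphism $\Omega_m(X)\to\kk^\times/2$ is trivial if it is trivial on a set of classes which generate all these quotients. In particular, if $G$ is finite, it is enough to test it on $\Omega_m(BG')$ for one subgroup $G'$ of odd index.

\subsection{Specialization}

\begin{lemma}\label{L:spec}
Let $R\subset\kk$ be a finitely generated ring containing $1/2$, and let $a\in R^\times$. If $a$ becomes a square under every homomorphism from $R$ to a finite field, then $a$ is a square in $\kk$.
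\end{lemma}
\begin{proof}
After inverting an element we may assume that $R$ is normal. If $a$ is not a square in $\kk$, then $R[\sqrt a]$ is a connected \'etale double cover of $R$. By the Chebotarev theorem for schemes of finite type over $\Z$ \cite{Se}, some closed point is inert.
\end{proof}

Given $(M,E)$, let $R$ contain the entries of the monodromy, of the form, of bases of $A$, $B$, $H$ and of $\Gamma$, together with the inverses of all determinants which occur. Then $\tau(M,E)$ is represented by a unit of $R$ whose image under any $R\to\F_q$ represents $\tau(M,E\otimes_R\F_q)$. In the same way we can arrange that $\delta(E)$ and $\kappa(M)$ are preserved.

\section{Comparison with the \'etale Chern class}\label{S:sp}

In this section $m\equiv3\pmod4$ and all bundles are symplectic. We first treat the quaternionic space forms and then reduce the general case to them.

\subsection{The \'etale Chern class}
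Let a group $G$ act symplectically on $R^{2r}$, where $1/2\in R$. There are compatible equivariant Chern classes $c_2\in H^4_G(\Spec R,\mu_{2^n}^{\otimes2})$. For $n=1$, the cap product with $c_2$ is a homomorphism
\[
H_3(G;\F_2)\to H^1(\Spec R,\mu_2),
\]
see \cite{So} and \cite[Section 1]{AV}. It is natural in $G$ and $R$, and is unchanged by adding a trivial summand. For $R=\kk$ it gives the class $c(E)\in H^3(M;\kk^\times/2)$.

\begin{theorem}\label{T:sp}
Let $M$ be a closed oriented manifold of dimension $m\equiv3\pmod4$ and let $E$ be a flat symplectic bundle over $M$. Then
\begin{equation}\label{E:sp}
\tau(M,E)=\big\langle c(E)\cup w_{m-3}(M),[M]\big\rangle .
\end{equation}
\end{theorem}

The proof occupies the remaining subsections. The right hand side of \eqref{E:sp} is a bordism invariant. It is defined over a finitely generated ring $R\subset\kk$, and after inverting an element of $R$ it is the class of a unit. By naturality and Lemma \ref{L:spec} we may therefore assume that $\kk=\F_q$.

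We shall use that, additively,
\begin{equation}\label{E:FP}
H^*(\Sp_{2r}(\F_q);\F_2)\cong\F_2[g_1,\dots,g_r]\otimes\Lambda[h_1,\dots,h_r],\qquad \deg g_i=4i,\quad \deg h_i=4i-1,
\end{equation}
see \cite{FP}. Over $\overline{\F}_q$ the class $c_2\in H^4(\SL_2(\F_q);\F_2)$ restricts on the centre $\{\pm1\}$ to the square of $c_1$ of the sign character. Hence
\begin{equation}\label{E:centre}
\text{all powers of $c_2$ restrict nontrivially to $\{\pm1\}$.}
\end{equation}

\subsection{The quaternionic space forms}
Let $Q$ be a Sylow $2$-subgroup of $\SL_2(\F_q)$. It is a generalized quaternion group, and $|Q|\ge8$ is the largest power of $2$ dividing $q^2-1$. Embed $Q$ in the unit quaternions and put $\Sigma_j=Q\backslash S^{4j+3}$, where $S^{4j+3}\subset\mathbb H^{j+1}$. The class $[\Sigma_j]$ generates $H_{4j+3}(Q;\Z)\cong\Z/|Q|$. Let $E_0$ be the flat bundle defined by $Q\subset\SL_2(\F_q)$. It is acyclic on $\Sigma_j$, since $|Q|$ is invertible and $Q$ has no invariant vectors.

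\begin{lemma}\label{L:forms}
$\tau(\Sigma_0,E_0)$ is not a square, and $\tau(\Sigma_j,E_0)=\tau(\Sigma_0,E_0)^{j+1}$.
\end{lemma}
\begin{proof}
The Hopf fibration makes $\Sigma_0$ a Seifert manifold over $S^2$ with three singular fibres. The regular fibre has monodromy $-1$. The singular fibres have monodromies of orders $4$, $4$ and $|Q|/2$; call the last one $g$. Cut $\Sigma_0$ into three solid tori and a product of a circle with a pair of pants. All the pieces and their common tori are acyclic, and a circle with monodromy $h$ has torsion $\det(1-h)=2-\tr h$. Thus $\tau(\Sigma_0,E_0)=4^{-1}\cdot2\cdot2\cdot(2-\tr g)$.

Suppose that $2-\tr g=a^2$ with $a\in\F_q$. Then $(g-1)/a$ lies in $\SL_2(\F_q)$ and has square $-g$, so it has order $|Q|$. This is impossible, as $Q$ is not cyclic.

For the second statement write $S^{4j+3}=S^{4j-1}*S^3$. The cells outside $S^{4j-1}$ can be taken to be the joins of $S^{4j-1}$ with the cells of $S^3$. Hence $C(\Sigma_j,\Sigma_{j-1};E_0)$ is $C(\Sigma_0,E_0)$ shifted by $4j$, and Lemma \ref{L:alg}(a) applies.
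\end{proof}

\begin{lemma}\label{L:chern}
$\langle c(E_0),[\Sigma_0]\rangle$ is not a square.
\end{lemma}
\begin{proof}
Take $2^n>|Q|$. The Frobenius acts on $\mu_{2^n}^{\otimes2}$ by $q^2$. So $c_2\in H^4(Q\times\widehat\Z;\mu_{2^n}^{\otimes2})$ is represented by cochains $\alpha\in C^4(Q;\Z/2^n)$ and $\beta\in C^3(Q;\Z/2^n)$ with $d\alpha=0$ and $d\beta=(q^2-1)\alpha$. If $z$ is an integral cycle representing $[\Sigma_0]$, then $\langle c(E_0),[\Sigma_0]\rangle$ corresponds to $\beta(z)$ modulo $2$.

Choose a chain $e$ with $\partial e=|Q|z$. Modulo $2$ it is a cycle with nonzero Bockstein, so it generates $H_4(Q;\F_2)\cong\F_2$. By \eqref{E:centre}, $\alpha(e)$ is odd. Now $|Q|\beta(z)=(q^2-1)\alpha(e)$ in $\Z/2^n$, and $(q^2-1)/|Q|$ is odd. Hence $\beta(z)$ is odd.
\end{proof}

\subsection{The three dimensional case}\label{SS:three}
For $m=3$ both sides of \eqref{E:sp} are homomorphisms from $\Omega_3(B\Sp_{2r}(\F_q))=H_3(\Sp_{2r}(\F_q);\Z)$ to $\F_q^\times/2\cong\Z/2$. By \eqref{E:FP} there is at most one nontrivial such homomorphism. By Lemmas \ref{L:forms}, \ref{L:chern} and \ref{L:elem}(c), both sides are nontrivial on $\Sigma_0$ with the sum of $E_0$ and a trivial bundle. So they agree.

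\subsection{Proof of Theorem \ref{T:sp}}
Write $m=4l+3$. The Wu classes $v_i(M)$ vanish for $i$ odd and for $2i>m$. Since $w=\Sq v$, we get
\begin{equation}\label{E:wu}
w_{4l}(M)=v_{2l}(M)^2,\qquad w_i(M)=0\quad\text{for }i>4l .
\end{equation}
Each $w_i(M)^2$ is the reduction of the Chern class $c_i(TM\otimes\mathbb C)$, so $w_{4l}(M)$ is the reduction of an integral class. Hence $w_{m-3}(M)\cap[M]$ is represented by a map $f:Y\to M$ from a closed oriented $3$-manifold. By Subsection \ref{SS:three}, \eqref{E:sp} is equivalent to
\begin{equation}\label{E:loc}
\tau(M,E)=\tau(Y,f^*E).
\end{equation}

The subgroup $\SL_2(\F_q)\wr\mathfrak S_r$ has odd index in $\Sp_{2r}(\F_q)$. Indeed, $|\Sp_{2r}(\F_q)|=q^{r^2}\prod_{i=1}^r(q^{2i}-1)$, and $q^{2i}-1$ has the same $2$-part as $i(q^2-1)$. By Subsection \ref{SS:gen} we may assume that $E=\pi_*E'$, where $\pi:M'\to M$ is a finite cover and $E'$ has rank two. As $w(M')=\pi^*w(M)$, the induced cover of $Y$ represents $w_{m-3}(M')\cap[M']$. Applying Lemma \ref{L:elem}(b) to both sides of \eqref{E:loc}, we are reduced to rank two.

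Let $X=B\SL_2(\F_q)$, and localize at $2$. By \eqref{E:FP}, $H_p(X;\Z)=0$ for $p>0$ unless $p\equiv3\pmod4$, and in that case it is a quotient of $H_p(Q;\Z)$. So $H_p(X;\Omega_{m-p})$ vanishes for $p\equiv1,2\pmod4$. For $p=4j+3$ it is generated by the products $\Sigma_j\times N$. For $p\equiv0\pmod4$ the group $\Omega_{m-p}$ is an $\F_2$-vector space, and by \eqref{E:FP} and \eqref{E:centre} the map
\[
H_p(\{\pm1\};\Omega_{m-p})\to H_p(X;\Omega_{m-p})
\]
is onto. It remains to check two kinds of examples.

If the monodromy lies in $\{\pm1\}$, then both sides of \eqref{E:loc} are trivial by Lemma \ref{L:elem}(c).

If $M=\Sigma_j\times N$ and $E=E_0$, then $\tau(M,E)=\tau(\Sigma_0,E_0)^{(j+1)\chi(N)}$ by Lemmas \ref{L:elem}(d) and \ref{L:forms}. On the other hand $T\Sigma_j\oplus\R=(j+1)\xi$, where $\xi$ is the quaternionic line bundle defined by $Q$. Hence $w_{4j}(\Sigma_j)=(j+1)w_4(\xi)^j$, and $w_4(\xi)^j$ is dual to $\Sigma_0$. So the image of $w_{m-3}(M)\cap[M]$ in $\Sigma_j$ is $(j+1)\chi(N)[\Sigma_0]$, and \eqref{E:sp} holds by Subsection \ref{SS:three}. This proves the theorem. \qed

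\section{Comparison with the spinor norm}\label{S:so}

In this section $m\equiv1\pmod4$. We first prove the formula for sums of line bundles, where the sign appears, and then pass to general bundles through dihedral groups and double covers.

\subsection{The characteristic classes of an orthogonal bundle}
Let $V$ be a nondegenerate quadratic space. The spinor norm $\SO(V)\to\kk^\times/2$ sends the product of the reflections in $v_1,\dots,v_{2l}$ to $\prod(v_i,v_i)$. For an admissible $E$ with fibre $V$ it defines a class $\theta(E)\in H^1(M;\kk^\times/2)$. Let $w_2(E)\in H^2(M;\F_2)$ be the obstruction to lifting the monodromy to $\operatorname{Spin}(V\otimes\overline\kk)$. For $\kk=\R$ and $V$ positive definite this is the usual Stiefel-Whitney class. Both classes are additive for orthogonal sums of admissible bundles.

We call a bundle \emph{diagonal} if it is an orthogonal sum $\bigoplus_i\langle a_i\rangle\otimes L_{x_i}$. If such an $E$ is admissible, then $\sum x_i=0$, and
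\begin{equation}\label{E:diag}
\delta(E)=\prod_ia_i,\qquad\theta(E)=\sum_ix_i\otimes a_i,\qquad w_2(E)=\sum_{i<j}x_ix_j .
\end{equation}
The last formula holds over any field, because the preimage of the diagonal group in the spin group is the same finite group as over $\R$.

\begin{theorem}\label{T:so}
Let $M$ be a closed oriented manifold of dimension $m\equiv1\pmod4$ and let $E$ be a flat orthogonal bundle over $M$, of even rank and with monodromy of determinant $1$. Then
\begin{equation}\label{E:so}
\tau(M,E)=\delta(E)^{\kappa(M)}\cdot(-1)^{\langle w_2(E)\cup w_{m-2}(M),[M]\rangle}\cdot\big\langle\theta(E)\cup w_{m-1}(M),[M]\big\rangle .
\end{equation}
\end{theorem}

The proof is completed in Subsection \ref{SS:proofso}. Let $D(M,E)$ be the quotient of the two sides of \eqref{E:so}. It is multiplicative for orthogonal sums, and by Proposition \ref{P:bord} it is a bordism invariant.

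\subsection{The torsion of Poincar\'e duality}
Let $N$ be a closed triangulated manifold of dimension $n$, not necessarily orientable, with orientation bundle $o$. For $y\in H^1(N;\F_2)$ put $F=L_0\oplus L_y$. Over each simplex $\sigma$ choose one of the two volume elements $\pm e_1\wedge e_2$ of $F$. Since $F$ has rank two, this also gives a volume element on $F\otimes L$ wherever $L$ is a line bundle with monodromy $\pm1$. The cap product with $[N]$ is then a quasi-isomorphism of even complexes
\[
\Phi:C^\bullet(N,F\otimes o)\to C_{n-\bullet}(N,F)=C^{n-\bullet}(N,F)^* .
\]
The class $t(\Phi)$ is unchanged if $\Phi$ is multiplied by a scalar. It is also independent of the sign conventions for the differentials, since one passes between these by multiplying the even dimensional chain groups by signs.

\begin{lemma}\label{L:dual}
$t(\Phi)=(-1)^{\langle y\cup w_{n-1}(N),[N]\rangle}$.
\end{lemma}
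\begin{proof}
Let $K$ be the triangulation, $K^*$ its dual and $K'$ its barycentric subdivision. Up to homotopy, $\Phi$ is given by
\[
C^\bullet(K,F\otimes o)\cong C_{n-\bullet}(K^*,F)\to C_{n-\bullet}(K',F)\leftarrow C_{n-\bullet}(K,F),
\]
where the arrows are subdivision maps. The isomorphism preserves volume elements if the cell dual to $\sigma$ is given the element chosen at the barycentre of $\sigma$.

A simplex $\sigma_0<\dots<\sigma_j$ of $K'$ lies in the interior of the cell dual to $\sigma_0$, and in the interior of $\sigma_j$. By Lemma \ref{L:alg}(b) and (d), the first arrow has $t=1$ if this simplex is given the volume element of $\sigma_0$. The second arrow has $t=1$ if it is given that of $\sigma_j$. The two elements differ by $(-1)^{y(\sigma_0,\sigma_j)}$, where $y$ now denotes the cocycle on $K'$ defined by our choices.

For $\sigma<\sigma'$, the number of chains from $\sigma$ to $\sigma'$ is odd, because their alternating sum is the value $\pm1$ of the M\"obius function of a Boolean lattice. So $t(\Phi)=(-1)^{y(z)}$, where $z$ is the sum of all edges of $K'$. This cycle represents $w_{n-1}(N)\cap[N]$ by \cite{HT}.
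\end{proof}

\subsection{Diagonal bundles}
For $x,y\in H^1(M;\F_2)$ put $E_{x,y}=L_0\oplus L_x\oplus L_y\oplus L_{x+y}$. Formula \eqref{E:kappa} below is due to Atiyah \cite{At} for $\kk=\R$.

\begin{proposition}\label{P:klein}
We have
\begin{align}
\kappa(M,L_x)-\kappa(M)&\equiv\langle x\cup w_{m-1}(M),[M]\rangle\pmod2,\label{E:kappa}\\
\tau(M,E_{x,y})&=(-1)^{\langle x\cup y\cup w_{m-2}(M),[M]\rangle}.\label{E:klein}
\end{align}
\end{proposition}
\begin{proof}
By Proposition \ref{P:bord}, both sides of each formula are bordism invariants of $(M,x,y)$. Both formulas hold when $x=0$, by Lemma \ref{L:elem}(c). Put $n=m-1$. The Gysin sequence of the universal real line bundle gives an exact sequence
\[
\Omega_m(X)\to\Omega_m(\R P^\infty\times X)\to\mathfrak N_n(X),
\]
whose last map takes the hypersurface dual to $x$, as an unoriented manifold. We use it with $X=\R P^\infty$, which carries $y$. It follows that we need only treat one triple $(M,x,y)$ for each closed $n$-manifold $N$ with a class $y$, provided that $x$ is dual to $N$.

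Let $\widehat N\to N$ be the orientation cover, and let $M$ be the double mapping cylinder of $N\leftarrow\widehat N\to N$. This is an oriented manifold and a circle bundle $\varpi:M\to N$, with two sections $N_\pm$. Let $x$ be dual to $N_+$, and pull $y$ back by $\varpi$. We have $w(M)|_{N_+}=w(N)(1+w_1(N))$.

A hypersurface $Y\subset N$ dual to $w_1(N)$ is orientable, of dimension $n-1\equiv3\pmod4$, and $w(N)|_Y=w(Y)(1+w_1(N))$. By \eqref{E:wu} applied to $Y$, the classes $w_{n-2}(N)$ and $w_{n-1}(N)$ vanish on $Y$. So their products with $w_1(N)$ are zero, and
\begin{equation}\label{E:numbers}
\langle x\,w_{m-1}(M),[M]\rangle\equiv\chi(N),\qquad\langle xy\,w_{m-2}(M),[M]\rangle=\langle y\,w_{n-1}(N),[N]\rangle .
\end{equation}

Give $M$ the cell structure of a double mapping cylinder. For a flat bundle $F$ on $N$ we then have
\[
C(M,F)=C(N,F)\oplus C(N,F)\oplus C(\widehat N,F)[-1].
\]
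Regard cochains with values in $F\otimes o$ as anti-invariant cochains on $\widehat N$, and define
\[
\iota:C(N,F)\oplus C(N,F\otimes o)[-1]\to C(M,F),\qquad\iota(a,b)=(a,a,b).
\]
Filter by the cells $\sigma$ of $N$. Each graded piece of $\iota$ is a quasi-isomorphism onto the cochains of the fibre, tensored with $F_\sigma$. The graded pieces of $C(M,F\otimes L_x)$ are acyclic complexes tensored with $F_\sigma$, since $L_x$ has monodromy $-1$ along the fibre.

Taking $F$ trivial, we get $\kappa(M,L_x)=0$ and
\[
\kappa(M)\equiv\dim H^{\bar0}(N)+\dim H^{\bar1}(N,o)\equiv\chi(N).
\]
With \eqref{E:numbers} this proves \eqref{E:kappa}.

Now take $F=L_0\oplus L_y$, so that $E_{x,y}=F\oplus(F\otimes L_x)$. On each cell over $\sigma$, give both summands the volume element chosen on $\sigma$ in Lemma \ref{L:dual}. The product of the two is a flat volume element of $E_{x,y}$. By Lemma \ref{L:alg}, $C(M,F\otimes L_x)$ has trivial square class and $t(\iota)=1$.

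On cohomology $\iota(a,b)=\varpi^*a+u\cup\varpi^*b$, where $u\in H^1(M,\varpi^*o)$ comes from the interval of the cylinder. Thus $u^2=0$, and $u$ has integral $\lambda=\pm2$ over the fibre. So the two summands are isotropic for \eqref{E:pair}, and they are paired by
\[
\Phi(b)(a):=\lambda\,s(j+1)\langle b\cup a,[N]\rangle,\qquad j=\deg b .
\]
By the Leibniz rule, this formula defines a chain map from $C(N,F\otimes o)[-1]$, with differential $-d$, to $C(N,F)^*$, with differential $\xi\mapsto-\xi\circ d$. It is the map of Lemma \ref{L:dual}, up to a scalar and sign conventions.

The complex $C(N,F)\oplus C(N,F)^*$, with the symmetric form given by evaluation, has trivial square class by Proposition \ref{P:strict}. The map $1\oplus\Phi$ preserves dualities. Hence $\tau(M,E_{x,y})=t(\Phi)$, and \eqref{E:klein} follows from Lemma \ref{L:dual} and \eqref{E:numbers}.
\end{proof}

\begin{lemma}\label{L:diag}
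$D(M,E)=1$ for every admissible diagonal bundle $E$.
\end{lemma}
\begin{proof}
Multiplying the form on $L_{x_i}$ by $a_i$ multiplies $\tau(M,E)$ by $a_i^{\kappa(M,L_{x_i})}$. By \eqref{E:diag} and \eqref{E:kappa}, the right hand side of \eqref{E:so} changes by the same factor. So we may assume that all $a_i=1$.

Since $M$ is oriented, $w_{m-2}=\Sq^1w_{m-3}$, and so $x^2w_{m-2}=\Sq^1(x^2w_{m-3})=0$ for every $x\in H^1(M;\F_2)$. Hence $D(M,L_x\oplus L_x)=1$ by Lemma \ref{L:elem}(c). Also $D(M,E_{x,y})=1$ by \eqref{E:klein}, since $w_2(E_{x,y})=x^2+xy+y^2$. These two relations allow us to replace a summand $L_x\oplus L_y$ of $E$ by $L_0\oplus L_{x+y}$ without changing $D$. Repeating this, we reach a trivial bundle of even rank.
\end{proof}

We can now extend $D$ to all orthogonal bundles. Put $D(M,E):=D(M,E\oplus\Lambda)$, where $\Lambda$ is any diagonal bundle for which $E\oplus\Lambda$ is admissible. If $\Lambda'$ is another choice, then
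\[
D(M,E\oplus\Lambda)=D(M,E\oplus\Lambda\oplus\Lambda'\oplus\Lambda')=D(M,E\oplus\Lambda')
\]
by Lemma \ref{L:diag}. The extension is multiplicative and is trivial on diagonal bundles. It is a bordism invariant, because $\Lambda$ can be built from the determinant character of $E$ and a trivial bundle.

\subsection{Bundles of rank two and double covers}
In this subsection $\kk=\F_q$.

\begin{lemma}\label{L:two}
$D(M,E)=1$ for every orthogonal bundle of rank two.
\end{lemma}
\begin{proof}
The orthogonal group of a plane over $\F_q$ is dihedral. By Subsection \ref{SS:gen} we may assume that the monodromy lies in a dihedral $2$-group $P$. The homology $H_*(P;\F_2)$ is generated by the images of the elementary abelian subgroups \cite{AM}. For $p\equiv1\pmod4$ the group $H_p(P;\Z)$ is annihilated by $2$ \cite{Ha}. So it consists of Bocksteins, and it too is generated by these subgroups.

The group $\Omega_{m-p}$ has a free summand only if $p\equiv1\pmod4$. Hence all the quotients $H_p(P;\Omega_{m-p})$ are generated by elementary abelian subgroups. A bundle with such monodromy is diagonal.
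\end{proof}

\begin{lemma}\label{L:cover}
If $\pi:M'\to M$ is a double cover and $E'$ is an orthogonal bundle on $M'$, then $D(M,\pi_*E')=D(M',E')$.
\end{lemma}
\begin{proof}
By Lemma \ref{L:two}, neither side changes when a line bundle is added to $E'$. So we may assume that $E'$ is admissible, of rank $r$ divisible by $4$, with $\delta(E')=1$. By Lemma \ref{L:elem}(b) and the projection formula, it suffices to show that $\theta(\pi_*E')$ and $w_2(\pi_*E')$ are the transfers of $\theta(E')$ and $w_2(E')$.

These are identities in $H^1$ and $H^2$ of $G\wr\Z/2$ with coefficients in $\F_2$, where $G$ is the special orthogonal group of the fibre. The module $H^1(G\times G)$ is induced, so $H^1(\Z/2;H^1(G\times G))=0$. By the spectral sequence of the split extension, classes of degree at most two are therefore detected on $G\times G$ and $\Z/2$. On $G\times G$ the identities express the additivity of $\theta$ and $w_2$. On $\Z/2$ the transfers vanish. So do the classes themselves: the exchange of the two factors has spinor norm $2^r\delta(E')=1$, and its $w_2$ is $\binom r2$ times the generator, by \eqref{E:diag}.
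\end{proof}

\subsection{Proof of Theorem \ref{T:so}}\label{SS:proofso}
Suppose first that $\kk=\F_q$, and let $V$ be the fibre of $E$. We may assume that the monodromy lies in a Sylow $2$-subgroup $P$ of $\operatorname{O}(V)$, and we show that the extended invariant $D$ is trivial. By \cite{CaF}, $P$ permutes the summands of an orthogonal decomposition of $V$ into planes and lines. So $E$ is an orthogonal sum of bundles $\pi_*E'$ with $\rank E'\le2$. Each cover $\pi$ is a composition of double covers, since $P$ is a $2$-group. Lemmas \ref{L:diag}, \ref{L:two} and \ref{L:cover} give $D(M,E)=1$.

For general $\kk$, triangulate $M$ and write the parallel transport along each edge as a product of an even number of reflections. Enlarge the ring $R$ of Section \ref{S:bord} so that it contains the coordinates of the reflection vectors $v$ and the numbers $(v,v)^{-1}$. Then $\theta(E)$ is compatible with every homomorphism $R\to\F_q$.

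The class $w_2(E)$ is represented by the cocycle of signs obtained by multiplying the vectors $v/\sqrt{(v,v)}$ around each triangle in the Clifford algebra. This takes place over an integral extension of $R$, to which $R\to\F_q$ extends with values in $\overline\F_q$. So $w_2(E)$ is preserved as well. Thus $D(M,E)$ is represented by a unit of $R$ which becomes a square in every finite field. By Lemma \ref{L:spec} it is trivial. \qed

\subsection{Consequences}

\begin{corollary}
Let $E$ be an admissible bundle over a closed oriented manifold $M$ of odd dimension $m$.
\begin{enumerate}
\item[(a)] If $f:M'\to M$ is a homotopy equivalence from a closed oriented manifold, then $\tau(M',f^*E)=\tau(M,E)$. The determinant in $E$ of the Whitehead torsion of $f$ is a square.
\item[(b)] If $M$ is spin and $m\equiv5$ or $7\pmod8$, then $\tau(M,E)=\delta(E)^{\kappa(M)}$.
\item[(c)] If $m\equiv1\pmod4$, $\kk=\R$ and the form on $E$ is positive definite, then $\tau(M,E)$ has the sign $(-1)^{\langle w_2(E)\cup w_{m-2}(M),[M]\rangle}$. This sign is $-1$ for some flat $\SO(4)$-bundle over a $5$-manifold.
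\end{enumerate}
\end{corollary}
\begin{proof}
The right hand sides of \eqref{E:sp} and \eqref{E:so} are homotopy invariants, by Wu's formula, and do not depend on the orientation. Together with Lemma \ref{L:alg}(c) this gives (a).

In (b) write $m=4l+1$ or $4l+3$ with $l$ odd. The Wu classes of a spin manifold vanish in degrees not divisible by $4$. Hence $w_i(M)=0$ for $i>4l-4$, and the characteristic numbers in \eqref{E:sp} and \eqref{E:so} vanish.

In (c) both $\delta(E)$ and $\theta(E)$ are trivial. For the example, take the bundle $E_{x,y}$ in the proof of Proposition \ref{P:klein}, with $N=\R P^2\times\R P^2$ and $y$ the generator of the first factor. Then $\langle y\,w_3(N),[N]\rangle=1$.
\end{proof}

\end{document}
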